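\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
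\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Kummer sums on a line]{The bias of Kummer sums in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study cubic Gauss sums to the moduli of norm $n^2+3Mn+9M^2$, where $M$ is given and only $n$ varies. For $M=1$ these are the root numbers of Shanks' simplest cubic fields. We prove that their sum over $n\le X$ cancels with a power saving, uniformly for all $M\le X$. When the moduli with a cube factor are included with Patterson's weights, we obtain an asymptotic formula for the smoothed sum. Its main term is positive and of order $X^{2/3}$, and for fixed $M$ the error is $O(X^{1/2+\eps})$. Thus Kummer's bias is present in each of these families separately, with a constant that depends on $M$ through a singular series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

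A cubic Gauss sum is known explicitly up to a cube root of unity, and the question of how that root varies with the modulus goes back to Kummer. This article treats the question when the modulus is confined to a one-parameter family.

Let $e(x)=e^{2\pi ix}$, $\omega=e(1/3)$ and $\cO=\Z[\omega]$. Call $c\in\cO$ \emph{primary} if $c\equiv1\pmod 3$. For such $c$ the normalized Gauss sum is
\[
g(c)=\frac1{|c|}\sum_{x\bmod c}\leg xc e\Bigl(\Tr\frac xc\Bigr),
\]
where the symbol is the cubic residue symbol. It satisfies
\begin{equation}\label{cube}
g(c)^3=\mu(c)\,c/|c|,
\end{equation}
so it has modulus one for square-free $c$ and vanishes otherwise. We put $g(-c)=g(c)$. For an integer $M\ge1$ we are interested in
\begin{equation}\label{aim}
\sum_{\substack{1\le n\le X\\ 3\nmid n}}g(c(n)),\qquad c(n)=n+3M(1+\omega).
\end{equation}
The points $c(n)$ lie on a horizontal line, and $4|c(n)|^2=L^2+27M^2$ with $L=2n+3M$. In other words, one of the two parameters which Gauss attached to a cubic character is held fixed. Of the roughly $X^2$ moduli with $|c|\ll X$, only about $X$ occur.

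Without this restriction the subject is well understood. Set
\begin{equation}\label{defG}
G(c)=\sum_{\substack{d^3\mid c\\ d\text{ primary}}}|d|\,g(c/d^3),
\qquad c_*=\frac{(2\pi)^{2/3}}{3\,\Gamma(2/3)} .
\end{equation}
The sum has at most one non-zero term, and $G(c)=g(c)$ when $c$ is cube-free. Patterson \cite{Pa1} identified the $G(c)$ with Fourier coefficients of Kubota's theta function. It follows that $G(c)$, averaged over a large disc, behaves like $c_*|c|^{-1/3}$. This is the source of the bias towards positive values which Kummer had observed. As far as we know, no cancellation at all has been proved in \eqref{aim} for any fixed $M\ge 1$.

Our main result establishes the bias on every line. Write $M'$ for the part of $M$ prime to $3$, and $R_k(M)$ for Ramanujan's sum, so that $R_3(M)$ is $2$ or $-1$ according as $3$ does or does not divide $M$. Define
\begin{equation}\label{sing}
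\fS(M)=\frac{2+3^{-1/3}R_3(M)}{3-3^{-1/3}}\cdot\frac1{\zeta(4/3)}\sum_{k\mid M'}k^{-1/3}.
\end{equation}
Throughout, $\theta=7/64$; see \S\ref{sec:theta}.

\begin{theorem}\label{th:main}
Let $W$ be a smooth function supported in $[1,2]$ and let $\eps>0$. Uniformly for $1\le M\le X$,
\begin{equation}\label{eq:main}
\sum_{3\nmid n}G(c(n))\,W\Bigl(\frac nX\Bigr)
=c_*\,\fS(M)\int_0^\infty\frac{W(t/X)}{|c(t)|^{1/3}}\,dt
+O_{W,\eps}\bigl(X^{1/2+\eps}M^{\theta}\bigr).
\end{equation}
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i)]
\item We have $\fS(M)\ge\fS(1)=0.157\ldots$. If $W\ge0$ is not identically zero, the main term is therefore $\gg X^{2/3}$. The error is $O(X^{39/64+\eps})$, so \eqref{eq:main} is an asymptotic formula in the whole range $M\le X$.
\item For fixed $M$ the error is essentially the square root of the number of terms.
\item The mean value of $\fS(M)$ is $2/3$, the density of the integers prime to $3$. Summation over $M$ thus recovers Patterson's density. On an individual line that density gives the wrong prediction: for $M=1$ it is too large by a factor of more than four.
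\end{enumerate}
\end{remarks}

At the price of a weaker exponent we can remove both the smoothing and the cube factors.

\begin{theorem}\label{th:sharp}
Uniformly for $1\le M\le X$,
\[
\sum_{\substack{1\le n\le X\\ 3\nmid n}}g(c(n))\ll_\eps X^{14/15+\eps}.
\]
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i)]
\item Both theorems may be summed over an arbitrary set of values of $M$, however sparse.
\item The exponent $14/15$ has not been optimized. We do not obtain an asymptotic formula for \eqref{aim} itself, because the sieve that removes the cube factors leaves an error larger than $X^{2/3}$.
\end{enumerate}
\end{remarks}

\subsection{Application to the simplest cubic fields}\label{sec:shanks}
Take $M=1$ and $Q_n=|c(n)|^2=n^2+3n+9$. Suppose that $Q_n$ is square-free. Then $3\nmid n$, and we let $\epsilon_n=\pm1$ be congruent to $n$ modulo $3$. The map $\chi_n(m)=\bigl(\frac m{\epsilon_nc(n)}\bigr)$ is a primitive cubic Dirichlet character of conductor $Q_n$. It belongs to Shanks' field \cite{Sh}, which is generated by a root of
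\[
T^3-nT^2-(n+3)T-1 .
\]
Cubic reciprocity gives $\bigl(\frac{\bar c}{c}\bigr)=1$ for $c=\epsilon_nc(n)$. Hence $g(c(n))=\tau(\chi_n)/\sqrt{Q_n}$, where $\tau(\chi_n)$ is the usual Gauss sum, and this is the root number of $L(s,\chi_n)$.

Since $\arg c(n)\ll1/n$, formula \eqref{cube} shows that
\begin{equation}\label{class}
\frac{\tau(\chi_n)}{\sqrt{Q_n}}
=\epsilon_n\mu(Q_n)\,\omega^{j(n)}e^{i\arg c(n)/3}
=\epsilon_n\mu(Q_n)\,\omega^{j(n)}+O(1/n)
\end{equation}
for a unique $j(n)\in\Z/3\Z$. In this family the Gaussian periods are, up to sign, translates of the three roots of Shanks' polynomial (see \cite{Le} for prime $Q_n$). The Kummer class $j(n)$ records which root corresponds to the principal period.

\begin{corollary}\label{cor}
Let $\mathcal N(X)$ be the set of $1\le n\le X$ with $Q_n$ square-free.
\begin{enumerate}[\rm(i)]
\item The sum of the root numbers of $L(s,\chi_n)$ over $n\in\mathcal N(X)$ is $O(X^{14/15+\eps})$.
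\item The Kummer sum $\tau(\chi_n)+\tau(\bar\chi_n)$ takes each sign for at least $\frac13|\mathcal N(X)|-O(X^{14/15+\eps})$ of these $n$.
\item The sums of $\epsilon_n\mu(Q_n)$ over the three Kummer classes in $\mathcal N(X)$ differ from one another by $O(X^{14/15+\eps})$.
\end{enumerate}
\end{corollary}

Here $|\mathcal N(X)|\asymp X$, by the square-free sieve for quadratic polynomials. We do not prove equidistribution among the six directions in \eqref{class}. That statement contains $\sum_{n\le X}\epsilon_n\mu(Q_n)=o(X)$, a case of Chowla's conjecture for an irreducible quadratic, and such cancellation is known only on average over the polynomial; see \cite{GMPP}. Nor can we restrict to prime conductors, which are not known to be infinite in number.

\subsection{The exponent \texorpdfstring{$\theta$}{theta}}\label{sec:theta}
By the theorem of Kim and Sarnak \cite{KS}, the local parameters at $p$ of a Maass newform have modulus at most $p^\theta$. Moreover its eigenvalue $\frac14+t^2$ satisfies $|\im t|\le\theta$. Theorem~\ref{th:main} involves only the group $\Gamma_0(9)$, which has no exceptional eigenvalue by a result of Huxley \cite{Hu}. This is why $X^\theta$ does not occur in \eqref{eq:main}. The main term dominates up to $M=X$ because $\theta<1/6$.

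\subsection{Previous works}
The analytic theory of cubic Gauss sums begins with Kubota \cite{Ku} and Patterson \cite{Pa1}. Heath-Brown and Patterson \cite{HBP} showed that the arguments of $g(c)$ are equidistributed as $c$ runs over the primes. Patterson \cite{Pa2} conjectured an asymptotic formula for the bias over primes. Heath-Brown \cite{HB} obtained an upper bound of nearly the conjectured size. Dunn and Radziwi\l\l\ \cite{DR} proved a smoothed form of the conjecture under GRH, and an unconditional proof is given in the recent preprint \cite{OA}.

All these results concern moduli which fill a two-dimensional region. They draw on Kubota's Dirichlet series and on the large sieve for the cubic symbol. To isolate a line from the Dirichlet series one would need angular characters of frequency up to $X$. Even square-root cancellation for each of them gives only the trivial bound for \eqref{aim}.

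Our argument is closer to the literature on sums of Fourier coefficients along quadratic polynomials. Sarnak \cite{Sa} related divisor sums of this kind to the spectral expansion of a product with Jacobi's theta function. Blomer and Harcos \cite{BH} for shifted convolutions, and Templier and Tsimerman \cite{TT} for the polynomials $n^2+d$, write the sum as a single Fourier coefficient of an automorphic function. They then bound that coefficient by a Sobolev norm. We use this technique, with a different automorphic function. Restriction from a quadratic field to $\Q$ is the basis of Asai's integral \cite{As}, which uses the zeroth Fourier coefficient. Integrals of cubic theta functions against ordinary automorphic forms occur in \cite{GJR}. The recent paper \cite{Cu} treats complete cubic exponential sums, over all moduli, through a Fourier coefficient of another restricted theta function.

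\subsection{Methods of proof}
The cubic theta function lives on hyperbolic three-space, and its multiplier is trivial on $\SL_2(\Z)$. Restrict it to a Euclidean half-plane whose boundary is the real axis. The result is a modular function of weight zero, though no longer an eigenfunction. Its $M$-th Fourier coefficient is a sum of $G(c)$ over our line.

We use all these half-planes at once. Tilting the half-plane multiplies the $n$-th term by an additive character, so Fourier inversion in the slope produces an arbitrary weight $W$. Forms of non-zero weight are never needed.

The restricted function grows like $y^{2/3}$ at the rational cusps and is not square-integrable. We subtract an incomplete Eisenstein series with the same growth. Its Fourier coefficients are sums of Ramanujan sums, and they give the main term. The remainder is bounded and is estimated by the spectral theory of $\Gamma_0(9)$. For Theorem~\ref{th:sharp} we repeat the argument after dilating by a cube $d^3$, which raises the level but keeps the multiplier trivial.

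\subsection{Structure of the article}
Section~\ref{sec:cubic} recalls the cubic theta function and computes the constant terms that we need. Section~\ref{sec:gl2} states a bound for Fourier coefficients on $\Gamma_0(N)$, whose proof is deferred to Section~\ref{sec:bounds}. The restriction is carried out in Section~\ref{sec:res}. The two theorems are deduced in Sections~\ref{sec:pf1} and~\ref{sec:pf2}. Implied constants may depend on $\eps$, whose value may change from line to line. We write $\sigma_0$ for the divisor function.

\section{Background on the cubic theta function}\label{sec:cubic}

\subsection{The upper half-space}
Let $\fH^3=\C\times\R_{>0}$, with the usual isometric action of $\SL_2(\C)$. The matrix $n_\xi=\mat1\xi01$ acts by $(z,v)\mapsto(z+\xi,v)$, and $\mat0{-1}10$ acts by
\begin{equation}\label{inv}
(z,v)\longmapsto\frac{(-\bar z,v)}{|z|^2+v^2}.
\end{equation}
To a cusp $\fa=\alpha/\gamma$, with $\alpha,\gamma\in\cO$ coprime, we attach the height
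\[
h_\fa(z,v)=\frac v{|\gamma z-\alpha|^2+|\gamma|^2v^2}.
\]
Then $h_\infty=v$, and $h_{\mathbf g\fa}(\mathbf gw)=h_\fa(w)$ for $\mathbf g\in\SL_2(\cO)$. Since $h_\fa\le1/v$ for $\fa\ne\infty$, the horoballs $\{h_\fa>1\}$ are pairwise disjoint.

For a smooth function $F$ we put
\[
\|F\|_w=|F(w)|+|\nabla F(w)|+|\nabla^2F(w)|,
\]
with derivatives and norms taken in the hyperbolic metric. This quantity is compatible with isometries.

\subsection{Patterson's theorem}
Let $\Gamma(3)$ be the principal congruence subgroup of level $3$ in $\SL_2(\cO)$. Kubota's character is defined on it by
\[
\kappa\mat pqrs=\leg rp\quad(r\ne0),\qquad \kappa\mat pq0s=1 .
\]
It extends to a character of $\Gamma_2=\SL_2(\Z)\Gamma(3)$ which is trivial on $\SL_2(\Z)$. From now on
\[
K=K_{1/3},\qquad\Lambda=4\pi/3^{3/2}.
\]

\begin{proposition}[{\cite{Pa1}; see also \cite[\S5]{DR}}]\label{prop:pat}
There is a smooth function $\Theta$ on $\fH^3$ with the following properties.
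\begin{enumerate}[\rm(i)]
\item $\Theta(\mathbf gw)=\bar\kappa(\mathbf g)\Theta(w)$ for $\mathbf g\in\Gamma_2$.
\item $\Theta$ is a Laplace eigenfunction of eigenvalue $8/9$, and $|\Theta|\in L^2(\Gamma_2\backslash\fH^3)$.
\item There are coefficients $b(c)$ of polynomial growth, with $b(c)=G(c)$ for $c\equiv\pm1\pmod3$, such that
\[
\Theta(z,v)=\tfrac12v^{2/3}+v\sum_{0\ne c\in\Z+3\cO}b(c)\,K(\Lambda|c|v)\,e^{i\Lambda\im(cz)} .
\]
\end{enumerate}
\end{proposition}

Our $\Theta$ is $3^{-5/2}$ times the complex conjugate of the theta function of \cite{Pa1,DR}. Their frequency $\mu$ is our $c/(\sqrt{-3})^3$.

\subsection{Removing the multiples of \texorpdfstring{$3$}{3}}
Put $\Theta_\xi(w)=\Theta(n_\xi w)$ and
\[
\Phi=\tfrac13\,(2\Theta-\Theta_\omega-\Theta_{-\omega}).
\]
If $c=a+3m\omega$ with $a,m\in\Z$, then $e^{i\Lambda\im(c\omega)}=e(a/3)$. Hence
\begin{equation}\label{Phi}
\Phi(z,v)=v\sum_{c\equiv\pm1\,(3)}G(c)\,K(\Lambda|c|v)\,e^{i\Lambda\im(cz)} .
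\end{equation}
For a primary $d$, let $D_d$ be the isometry $(z,v)\mapsto(d^3z,|d|^3v)$, and let $N_d=9|d|^6$.

\begin{lemma}\label{lem:inv}
Let $\mathbf g=\mat pqrs\in\Gamma_0(N_d)\subset\SL_2(\Z)$. Then $\mathbf g'=D_d\mathbf gD_d^{-1}=\mat p{qd^3}{r/d^3}s$ lies in $\SL_2(\cO)$ and leaves $\Phi$ invariant. In particular $\Phi\circ D_d$ is invariant under $\Gamma_0(N_d)$.
\end{lemma}

\begin{proof}
The entry $r'=r/d^3$ lies in $9\cO$, which gives the first assertion. The group $\Gamma_0(N_d)$ is generated by $-1$, by $n_1$, and by its elements congruent to $1$ modulo $3$. The case of $-1$ is trivial. For $n_1$, the map $\mathbf g'$ is translation by $d^3\in\Z+3\cO$, which fixes every $\Theta_\xi$.

Suppose that $\mathbf g\equiv1\pmod3$, and let $\xi\in\cO$. The matrix $n_\xi\mathbf g'n_{-\xi}$ lies in $\Gamma(3)$ and has first column $(p+r'\xi,r')$. If $r=0$, then $\kappa$ is trivial on it. If $r\ne0$, cubic reciprocity and its supplements show that $\bigl(\frac{r'}{c}\bigr)$ depends on the primary $c$ only modulo $r'$ and modulo $9$. As $9\mid r'$, we get
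\[
\kappa(n_\xi\mathbf g'n_{-\xi})=\leg{r'}{p+r'\xi}=\leg{r'}p=\leg rp=\kappa(\mathbf g)=1 .
\]
The third equality holds because $d^3$ is a cube prime to $p$. So $\mathbf g'$ fixes every $\Theta_\xi$.
\end{proof}

\subsection{Constant terms}
Each $\Theta_\xi$ with $\xi\in\cO$ is a square-integrable eigenfunction for a subgroup of finite index in $\SL_2(\cO)$. At a cusp $\fa$ it is therefore a constant multiple of $h_\fa^{2/3}$, plus a function which decays exponentially in $h_\fa$ together with its derivatives. We call the multiple its \emph{constant} at $\fa$. Let $A(\fa)$ be the constant of $\Phi$. It takes only finitely many values.

\begin{lemma}\label{lem:const}
We have $A(\infty)=0$. For a reduced fraction $a/k\in\Q$ we have $A(a/k)=\frac12\beta(k)$, where
\[
\beta(k)=\begin{cases}2/3&\text{if }3\nmid k,\\ 1&\text{if }3\,\|\,k,\\ 0&\text{if }9\mid k.\end{cases}
\]
\end{lemma}

\begin{proof}
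By Lemma~\ref{lem:inv} with $d=1$, it is enough to treat the four cusps $\infty$, $0$, $\pm\frac13$ of $\Gamma_0(9)$. The function $\Theta$ is invariant under $\SL_2(\Z)$, so its constant is $\frac12$ at all four. The constants of $\Theta_{\pm\omega}$ at $\infty$ are also $\frac12$, whence $A(\infty)=0$.

Let $k=\pm3$, $\mathbf g=\mat10k1$ and $\xi=\pm\omega$. Then
\[
\Theta_\xi(\mathbf gw)=\bar\kappa(n_\xi\mathbf gn_{-\xi})\,\Theta_\xi(w),
\qquad\kappa(n_\xi\mathbf gn_{-\xi})=\leg3{1+k\xi}.
\]
The prime $1+3\omega$ has norm $7$, and modulo it $3^2\equiv2\equiv\omega$. The prime $1-3\omega$ has norm $13$, and modulo it $3^4\equiv3\equiv\omega^2$. So as $\xi$ runs over $\pm\omega$, the symbol takes the values $\omega$ and $\omega^2$.

The matrix $\mathbf g$ fixes the cusp $0$ and multiplies $\Theta_{\pm\omega}$ by a factor different from $1$. Both constants at $0$ therefore vanish, and $A(0)=\frac13$. Since $\mathbf g\infty=1/k$, the constants of $\Theta_{\pm\omega}$ at $1/k$ add up to $\frac12(\omega+\omega^2)=-\frac12$. Hence $A(1/k)=\frac12$.
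\end{proof}

Fix a smooth $\psi\colon\R_{>0}\to[0,1]$ which vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. Put $\Psi(h)=\psi(h)h^{2/3}$. The description of $\Phi$ at the cusps gives
\begin{equation}\label{trunc}
\Phi=\Phi^\flat+\sum_\fa A(\fa)\,\Psi(h_\fa),\qquad
\|\Phi^\flat\|_w\ll1,\qquad\|\Psi(h_\fa)\|_w\ll h_\fa(w)^{2/3}.
\end{equation}
The sum is locally finite, and at each point at most one cusp contributes.

\section{Background on automorphic functions for \texorpdfstring{$\Gamma_0(N)$}{Gamma0(N)}}\label{sec:gl2}

\subsection{Spectral decomposition}
Let $\fH$ be the upper half-plane, with measure $y^{-2}dx\,dy$ and Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)$. The orthogonal complement of the constants in $L^2(\Gamma_0(N)\backslash\fH)$ is spanned by an orthonormal basis of Maass cusp forms together with the Eisenstein series. We write $\int d\varphi$ for the spectral measure: counting measure on the cusp forms, and $dt/4\pi$ on each family of Eisenstein series. For $m\ge1$, the $m$-th Fourier coefficient at infinity of a form $\varphi$ with eigenvalue $\frac14+t_\varphi^2$ is
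\[
\rho_\varphi(m)\,y^{1/2}K_{it_\varphi}(2\pi my).
\]
If $f$ is smooth and both $f$ and $\Delta f$ are bounded, the spectral expansion of $f$ converges absolutely and locally uniformly \cite[Theorem~7.3]{Iw}.

The large sieve of Deshouillers and Iwaniec \cite[Theorem~2]{DI}, applied to a single index $k\ge1$, gives
\begin{equation}\label{DI}
\int_{|t_\varphi|\le T}\frac{|\rho_\varphi(k)|^2}{\cosh\pi t_\varphi}\,d\varphi\ll T^2+\frac{k^{1+\eps}}N\qquad(T\ge1).
\end{equation}

\subsection{Fourier coefficients of bounded functions}
Put $\theta_9=0$, and $\theta_N=\theta$ for $N\ne9$. By \S\ref{sec:theta} we have $|\im t_\varphi|\le\theta_N$. For a function of period one we write
\[
\widehat f(M,y)=\int_0^1f(x+iy)\,e(-Mx)\,dx .
\]

\begin{proposition}\label{prop:coef}
Let $f$ be a smooth function on $\Gamma_0(N)\backslash\fH$ with $|f|\le B$ and $|\Delta f|\le BU^2$, where $U\ge1$. For all $M\ge1$ and $y>0$,
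\[
\widehat f(M,y)\ll(MNU)^\eps\,B\,U\,N^{1/2}\,y^{1/2}M^\theta\bigl(1+(My)^{-\theta_N-\eps}\bigr).
\]
\end{proposition}

Estimates of this type are standard. We need the dependence on $N$ and $U$, so we give the proof in Section~\ref{sec:bounds}.

\section{Restriction to half-planes}\label{sec:res}

Let $1\le M\le X$ and let $d$ be primary. For $u\in\R$ put $U=\sqrt{1+u^2}$ and
\[
S_d(u)=\sum_{\substack{n\in\Z,\ 3\nmid n\\ d^3\mid c(n)}}
G\Bigl(\frac{c(n)}{d^3}\Bigr)K\Bigl(\frac{|c(n)|}X\Bigr)e^{iu\re c(n)/X}.
\]
The corresponding integral is
\[
I(u)=\int_\R|c(t)|^{-1/3}K\Bigl(\frac{|c(t)|}X\Bigr)e^{iu\re c(t)/X}\,dt .
\]
This section is devoted to the following estimates.

\begin{proposition}\label{prop:S}
Uniformly in all parameters,
\begin{align}
S_1(u)&=c_*\fS(M)\,I(u)+O\bigl(U^3X^{1/2+\eps}M^\theta\bigr),\label{S1}\\
S_d(u)&\ll(|d|UX)^\eps\bigl(|d|^5X^{2/3}+|d|^2U^{13/6}X^{1/2+\theta}\bigr).\label{Sd}
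\end{align}
\end{proposition}

\subsection{The unipotent integral}
Define $\iota\colon\fH\to\fH^3$ by
\[
\iota(x+iy)=(x+iuv,\,v),\qquad v=y/U .
\]
This is a Euclidean isometry onto a tilted half-plane. It commutes with real translations and, by \eqref{inv}, with the inversion. It therefore commutes with $\SL_2(\R)$. By Lemma~\ref{lem:inv}, the function
\[
f=\Phi\circ D_d\circ\iota
\]
is invariant under $\Gamma_0(N_d)$.

We have $\im(c\,(x+iuv))=x\im c+uv\re c$. The elements $c\equiv\pm1\pmod3$ with $\Lambda\im c=2\pi M$ are exactly the $c(n)$ with $3\nmid n$. So \eqref{Phi} gives
\begin{equation}\label{unip}
\widehat f(M,y)=|d|^3v\,S_d(u)\qquad\text{for}\quad v=\frac1{\Lambda X},\quad y=Uv .
\end{equation}
All Fourier coefficients below are evaluated at this value of $y$.

\subsection{Decomposition of \texorpdfstring{$f$}{f}}
In \eqref{trunc} we single out the cusps on the boundary of $D_d\iota(\fH)$. These are $\infty$, where $A$ vanishes, and the points $d^3a/k$ with $a/k\in\Q$ reduced and $k\ge1$. After cancelling the common factor $(d^3,k)$, we find for $z=x+iy\in\fH$ that
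\[
h_{d^3a/k}(D_d\iota z)=\frac{w_k\,y}{|kz-a|^2},
\qquad w_k=\frac{|(d^3,k)|^2}{|d|^3U}\le\frac{|d|^3}U .
\]
Write $f=P+f_0$, where
\[
P(z)=\sum_{a/k\in\Q}A\Bigl(\frac{d^3a}k\Bigr)\Psi\Bigl(\frac{w_k\,y}{|kz-a|^2}\Bigr).
\]
By Lemma~\ref{lem:inv}, the value $A(d^3a/k)$ depends only on the $\Gamma_0(N_d)$-orbit of $a/k$. The same lemma shows that $P$, and hence $f_0$, is invariant under $\Gamma_0(N_d)$. Unfolding the translations gives
\begin{equation}\label{Phat}
\widehat P(M,y)=\sum_{k\ge1}\mathcal A_k\int_\R\Psi\Bigl(\frac{w_k\,y}{k^2(x^2+y^2)}\Bigr)e(-Mx)\,dx,
\end{equation}
where
\[
\mathcal A_k=\sum_{\substack{a\bmod k\\(a,k)=1}}A\Bigl(\frac{d^3a}k\Bigr)e\Bigl(-\frac{Ma}k\Bigr).
\]

\subsection{The bounded part}
The half-plane also meets horoballs at the other cusps. The next lemma shows that it cannot go far into them.

\begin{lemma}\label{lem:f0}
We have $f_0\ll|d|^2U^{2/3}$ and $\Delta f_0\ll|d|^2U^{8/3}$.
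\end{lemma}

\begin{proof}
Let $\fa=\alpha/\gamma$ be a finite cusp for which $s=\im\bigl(\alpha/(\gamma d^3)\bigr)$ is not zero. Then
\[
|\gamma d^3|^2\,|s|=\bigl|\im\bigl(\alpha\overline{\gamma d^3}\bigr)\bigr|\ge\sqrt3/2 .
\]
For every $v>0$ we have
\[
(uv-s)^2+v^2=U^2v^2+s^2-2uvs\ge2v|s|\,(U-|u|)\ge v|s|/U .
\]
Hence at every point of $D_d\iota(\fH)$,
\[
h_\fa\le\frac{|d|^3v}{|\gamma d^3|^2\bigl((uv-s)^2+v^2\bigr)}\le\frac2{\sqrt3}\,|d|^3U .
\]
By \eqref{trunc} it follows that $f_0=F\circ\iota$ for a smooth function $F$ on $\fH^3$ with $\|F\|_w\ll|d|^2U^{2/3}$ for all $w\in\iota(\fH)$. This proves the first bound.

Since $\iota$ is a Euclidean isometry, $\Delta f_0$ equals $U^2v^2$ times the sum of two second derivatives of $F$ along Euclidean unit vectors. Each of these derivatives is $O(v^{-2}\|F\|_w)$, which proves the second bound.
\end{proof}

We apply Proposition~\ref{prop:coef} with $N=N_d$ and $B\asymp|d|^2U^{2/3}$. As $y\asymp U/X$ and $M\le X$, we obtain
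\begin{equation}\label{f0hat}
\frac{\widehat{f_0}(M,y)}{|d|^3v}\ll(|d|UX)^\eps\,|d|^2U^{13/6}X^{1/2}M^\theta\Bigl(\frac XM\Bigr)^{\theta_{N_d}}.
\end{equation}
This is acceptable in \eqref{Sd}. It is also acceptable in \eqref{S1}, because $\theta_9=0$.

\subsection{The Eisenstein part for general \texorpdfstring{$d$}{d}}
Let $k_0=(k,N_d)$. Two reduced fractions $a/k$ and $a'/k$ with $a\equiv a'\pmod{k_0}$ are equivalent under $\Gamma_0(N_d)$. Indeed, after an integer translation their numerators are congruent modulo $N_d$.

Split $\mathcal A_k$ according to the class $a_0$ of $a$ modulo $k_0$. For $(a_0,k_0)=1$, M\"obius inversion gives
\[
\sum_{\substack{a\bmod k,\ (a,k)=1\\ a\equiv a_0\,(k_0)}}e\Bigl(-\frac{Ma}k\Bigr)
=\sum_{\substack{l\mid k\\(l,k_0)=1}}\mu(l)
\sum_{\substack{a\bmod k,\ l\mid a\\ a\equiv a_0\,(k_0)}}e\Bigl(-\frac{Ma}k\Bigr).
\]
The inner sum vanishes unless $k/(lk_0)$ divides $M$, and in that case it has modulus $k/(lk_0)\le(k,M)$. Thus $\mathcal A_k\ll N_d\,\sigma_0(M)\,(k,M)$.

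The integral in \eqref{Phat} is $O(w_k^{2/3}k^{-4/3}y^{1/3})$, and $\sum_k(k,M)k^{-4/3}\ll\sigma_0(M)$. Therefore
\[
\frac{\widehat P(M,y)}{|d|^3v}\ll M^\eps\,\frac X{|d|^3}\cdot|d|^6\cdot\frac{|d|^2}{U^{2/3}}\cdot\Bigl(\frac UX\Bigr)^{1/3}
\ll|d|^5X^{2/3+\eps}.
\]
Together with \eqref{unip} and \eqref{f0hat}, this proves \eqref{Sd}.

\subsection{Main term}
Now let $d=1$. Then $w_ky=v$, and $\mathcal A_k=\frac12\beta(k)R_k(M)$ by Lemma~\ref{lem:const}. We replace $\Psi(h)$ by $h^{2/3}$ in \eqref{Phat}. The difference is $O(\min(1,h^{2/3}))$. Since $y\ge v$, the $k$-th integral changes by
\[
O\bigl(\min(v^{1/2}k^{-1},\,v^{1/3}k^{-4/3})\bigr).
\]
As $|R_k(M)|\le(k,M)$, the total change is $O(\sigma_0(M)\,v^{1/2}\log(1/v))$.

Ramanujan's expansion of the divisor sum, with the Euler factor at $3$ treated separately, gives
\[
\sum_{k\ge1}\frac{\beta(k)R_k(M)}{k^{4/3}}
=\Bigl(\frac23+\frac{R_3(M)}{3^{4/3}}\Bigr)\frac{\sum_{k\mid M'}k^{-1/3}}{(1-3^{-4/3})\,\zeta(4/3)}=\fS(M).
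\]
We conclude that
\begin{equation}\label{P1}
\frac{\widehat P(M,y)}v=\frac{\fS(M)}{2v^{1/3}}\,J+O(X^{1/2+\eps}),
\qquad J=\int_\R\frac{e(-Mx)\,dx}{(x^2+u^2v^2+v^2)^{2/3}} .
\end{equation}

To evaluate $J$, insert $Y^{-2/3}=\Gamma(2/3)^{-1}\int_0^\infty p^{2/3}e^{-pY}\,dp/p$. Integrate the Gaussian in $x$, and write $e^{-pu^2v^2}$ as the Fourier transform of a Gaussian. With $\varrho^2=(2\pi M)^2+\eta^2$, this gives
\begin{align*}
J&=\frac1{2\,\Gamma(2/3)}\int_\R e^{iuv\eta}\int_0^\infty p^{-1/3}e^{-pv^2-\varrho^2/4p}\,\frac{dp}p\,d\eta\\
&=\frac1{\Gamma(2/3)}\int_\R e^{iuv\eta}\Bigl(\frac{2v}\varrho\Bigr)^{1/3}K(\varrho v)\,d\eta .
\end{align*}
All these integrals converge absolutely. Substitute $\eta=\Lambda\re c(t)$, so that $\varrho=\Lambda|c(t)|$. Then
\[
\frac J{2v^{1/3}}=\frac{(\Lambda/2)^{2/3}}{\Gamma(2/3)}\,I(u)=c_*\,I(u).
\]
With \eqref{unip}, \eqref{f0hat} and \eqref{P1}, this proves \eqref{S1} and completes the proof of Proposition~\ref{prop:S}.\qed

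\begin{remark}
The constants can be tested on the excluded line $M=0$. There $g(n)=\mu^2(n)$, so
\[
\sum_{n\ge1,\ 3\nmid n}G(n)n^{-s}=\frac{\zeta_3(s)\,\zeta_3(3s-1)}{\zeta_3(2s)},
\qquad\zeta_3(s)=(1-3^{-s})\zeta(s).
\]
By the functional equation of $\zeta$, the residue at $s=2/3$ is $c_*$ times the value at $s=4/3$ of the continuation of $\sum_k\beta(k)R_k(0)k^{-s}$. This agrees with Lemma~\ref{lem:const} and with the normalization in Proposition~\ref{prop:pat}.
\end{remark}

\section{Proof of Theorem~\ref{th:main}}\label{sec:pf1}

Let $W$ be smooth and compactly supported in $(0,2]$. Put
\begin{equation}\label{phi}
\phi(s)=\frac{W\bigl(s-\frac{3M}{2X}\bigr)}{K(|s+ib|)},\qquad b=\frac{3\sqrt3\,M}{2X},
\end{equation}
and write $\phi(s)=\int_\R\check\phi(u)e^{ius}\,du$. Taking $s=\re c(t)/X$, we get
\[
W\Bigl(\frac tX\Bigr)=K\Bigl(\frac{|c(t)|}X\Bigr)\int_\R\check\phi(u)\,e^{iu\re c(t)/X}\,du
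\]
for every real $t$. Consequently
\begin{align}
\sum_{\substack{3\nmid n\\ d^3\mid c(n)}}G\Bigl(\frac{c(n)}{d^3}\Bigr)W\Bigl(\frac nX\Bigr)
&=\int_\R\check\phi(u)\,S_d(u)\,du,\label{invsum}\\
\int_0^\infty\frac{W(t/X)}{|c(t)|^{1/3}}\,dt&=\int_\R\check\phi(u)\,I(u)\,du.\label{invint}
\end{align}

If $W$ is supported in $[1,2]$ and $M\le X$, then $\phi$ is supported in $[1,4]$ and $b\le3$. The function $K$ is smooth and positive, so the derivatives of $\phi$ are bounded independently of $M$ and $X$. In particular $\check\phi(u)\ll_WU^{-5}$. Inserting \eqref{S1} into \eqref{invsum} with $d=1$ and using \eqref{invint}, we obtain \eqref{eq:main}.\qed

\section{Proof of Theorem~\ref{th:sharp}}\label{sec:pf2}

We may assume that $X$ is large. Put
\[
T=X^{1/15},\qquad Z=X^{1/30}.
\]

\subsection{Smoothing}
Choose a smooth $W$ with values in $[0,1]$, supported in $[1/T,1+1/T]$ and equal to $1$ on $[2/T,1]$, such that $W^{(j)}\ll_jT^j$. Since $|g|\le1$, replacing the sharp cutoff by $W(n/X)$ costs $O(X/T)$.

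Define $\phi$ by \eqref{phi}. We have $K(r)=r^{-1/3}\bigl(k_0(r)+r^{2/3}k_1(r)\bigr)$, where $k_0$ and $k_1$ are entire and $k_0(0)\ne0$. Hence $1/K(|s+ib|)$ is bounded for $0<s\le4$, and for $j\ge1$ its $j$-th derivative is $O_j(s^{1/3-j})$. The derivatives of $W$ are supported on a set of measure $O(1/T)$. Leibniz's rule now gives $\|\phi^{(j)}\|_{L^1}\ll_jT^{j-1}$ for $j\ge1$, and so
\begin{equation}\label{phihat}
\check\phi(u)\ll U^{-1}(1+U/T)^{-3}.
\end{equation}

Inverting \eqref{defG}, we have
\begin{equation}\label{mob}
g(c)=\sum_{\substack{d^3\mid c\\ d\text{ primary}}}\mu(d)\,|d|\,G(c/d^3).
\end{equation}
We treat the ranges $|d|\le Z$ and $|d|>Z$ separately.

\subsection{Small cubes}
By \eqref{invsum}, \eqref{Sd} and \eqref{phihat}, the terms with $|d|\le Z$ contribute
\[
\ll X^\eps\sum_{|d|\le Z}\bigl(|d|^6X^{2/3}+|d|^3T^{13/6}X^{1/2+\theta}\bigr)
\ll X^\eps\bigl(Z^8X^{2/3}+Z^5T^{13/6}X^{1/2+\theta}\bigr).
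\]
This is $O(X^{14/15+\eps})$, because $\frac8{30}+\frac23=\frac{14}{15}$ and $\frac16+\frac{13}{90}+\frac{39}{64}<\frac{14}{15}$.

\subsection{Large cubes}
A non-zero term of \eqref{mob} has modulus $|D|$ for some primary multiple $D$ of $d$ with $D^3\mid c$. Let $\nu(D)$ be the number of $1\le n\le2X$ with $D^3\mid c(n)$. By the divisor bound, the terms with $|d|>Z$ contribute
\[
\ll X^\eps\sum_{\substack{|D|>Z\\ D\text{ primary}}}|D|\,\nu(D).
\]

First suppose that $|D|\le X^{2/7}$. Write $D=kD_0$, where $k$ is a positive integer and $D_0$ has no rational prime factor. As $D$ is prime to $3$, the element $D_0^3$ has no rational prime factor either. The least positive integer divisible by $D^3$ is therefore $k^3|D_0|^6$, so that
\[
\nu(D)\ll\frac X{k^3|D_0|^6}+1 .
\]
Moreover $\nu(D)=0$ unless $k^3\mid M$. Since $k|D_0|>Z$, the sum of $|D|\,\nu(D)$ over this range is
\[
\ll\frac X{Z^2}\sum_{k^3\mid M}\ \sum_{D_0}\frac1{|D_0|^3}+X^{6/7}\ll X^{14/15+\eps}.
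\]

Now suppose that $Y<|D|\le2Y$ with $Y\ge X^{2/7}$. Write $c(n)=c_0D^3$. Then $0<|c_0|\ll X/Y^3$, so there are $O(X^2/Y^6)$ choices of $c_0$. Put $D=r+s\omega$ with $r,s\in\Z$. There are $O(Y)$ choices of $s$, and $r$ must satisfy
\[
\im\bigl(c_0(r+s\omega)^3\bigr)=3\sqrt3\,M/2 .
\]
The coefficients of $r^3$ and $r^2$ on the left are $\im c_0$ and $3s\im(c_0\omega)$. Both vanish only if $c_0$ is real and $s=0$, and then the equation has no solution. In all other cases it has at most three. So this dyadic range contributes $O(Y\cdot Y\cdot X^2/Y^6)$ to the sum of $|D|\,\nu(D)$. Summing over dyadic $Y\ge X^{2/7}$ gives $O(X^{6/7})$.

All contributions are $O(X^{14/15+\eps})$, and Theorem~\ref{th:sharp} follows.\qed

\subsection{Proof of Corollary~\ref{cor}}
Let $M=1$ and $3\nmid n$. Then $c(n)$ is prime to $3$ and has no rational prime factor. So $c(n)$ is square-free exactly when $Q_n$ is, and (i) is Theorem~\ref{th:sharp}. Combining (i) with \eqref{class}, we get
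\begin{equation}\label{six}
\sum_{n\in\mathcal N(X)}\epsilon_n\mu(Q_n)\,\omega^{j(n)}\ll X^{14/15+\eps}.
\end{equation}

The real part of each term is $\pm\frac12$ or $\pm1$, and for large $n$ it has the sign of the Kummer sum. Let $N_\pm$ be the number of terms of each sign. Then $N_\pm\le2N_\mp+O(X^{14/15+\eps})$, which gives (ii).

Finally, the left side of \eqref{six} is $E_0+\omega E_1+\omega^2E_2$, where the $E_j$ are the three real sums in (iii). Its squared modulus is $\frac12\sum_{i<j}(E_i-E_j)^2$, which gives (iii).\qed

\section{Bounds for Fourier coefficients}\label{sec:bounds}

It remains to prove Proposition~\ref{prop:coef}.

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:hecke}
For $M,N,T\ge1$,
\[
\int_{|t_\varphi|\le T}\frac{|\rho_\varphi(M)|^2}{\cosh\pi t_\varphi}\,d\varphi\ll T^2M^{2\theta}(MN)^\eps .
\]
\end{lemma}

\begin{proof}
The left side does not depend on the choice of orthonormal bases. Choose them so that each $\varphi$ is a linear combination of the functions $\varphi_0(lz)$, $l\mid N$, for a single newform $\varphi_0$. For cusp forms this is Atkin--Lehner theory. For the Eisenstein series with a given parameter $t\ne0$, see \cite{Yo}. Then
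\[
\sum_{m\ge1}\rho_\varphi(m)m^{-s}=L(s,\varphi_0)\sum_{l\mid N}x_l\,l^{-s}
\]
for some numbers $x_l$.

The $m$-th coefficients of $L(s,\varphi_0)$ and of its reciprocal are $O(m^{\theta+\eps})$. Solving for $x_l$ gives $x_l\ll\sum_{k\mid l}|\rho_\varphi(k)|\,(l/k)^{\theta+\eps}$. It follows that
\[
\rho_\varphi(M)\ll M^{\theta+\eps}\sum_{k\mid(M,N)}|\rho_\varphi(k)| .
\]
Now apply Cauchy's inequality and \eqref{DI}, noting that $k\le N$.
\end{proof}

\begin{lemma}\label{lem:bessel}
Let $x>0$, and let $t$ be either real, or purely imaginary with $|t|\le\theta_N$. Then
\[
(\cosh\pi t)^{1/2}\,|K_{it}(x)|\ll(1+|t|)^\eps\,(1+x^{-\theta_N-\eps}).
\]
\end{lemma}

\begin{proof}
For $|t|\le1$, the formula $K_\nu(x)=\int_0^\infty e^{-x\cosh s}\cosh(\nu s)\,ds$ gives
\[
|K_{it}(x)|\le K_{\theta_N+\eps}(x)\ll x^{-\theta_N-\eps}.
\]
For real $t$ with $|t|>1$ we use
\[
K_{it}(x)=\frac1{8\pi i}\int_{\re s=\eps}\Gamma\Bigl(\frac{s+it}2\Bigr)\Gamma\Bigl(\frac{s-it}2\Bigr)\Bigl(\frac x2\Bigr)^{-s}ds .
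\]
By Stirling's formula, the integrand at $s=\eps+i\eta$ is
\[
\ll x^{-\eps}e^{-\frac\pi2\max(|\eta|,|t|)}\bigl((1+|\eta+t|)^{\eps-1}+(1+|\eta-t|)^{\eps-1}\bigr).
\]
Its integral over $\eta$ is $O(x^{-\eps}|t|^\eps e^{-\pi|t|/2})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:coef}}
The constant function has no $M$-th Fourier coefficient. The spectral expansion therefore gives
\[
\widehat f(M,y)=y^{1/2}\int\langle f,\varphi\rangle\,\rho_\varphi(M)\,K_{it_\varphi}(2\pi My)\,d\varphi .
\]
Put $m_\varphi=1+U^{-2}(\frac14+t_\varphi^2)$. The quotient $\Gamma_0(N)\backslash\fH$ has volume $O(N^{1+\eps})$, so Parseval's identity yields
\[
\int|\langle f,\varphi\rangle|^2m_\varphi^2\,d\varphi\le\|f-U^{-2}\Delta f\|_{L^2}^2\ll B^2N^{1+\eps}.
\]
Next apply Lemmas~\ref{lem:hecke} and~\ref{lem:bessel} to the range $|t_\varphi|\le U$ and to the dyadic ranges beyond it. This gives
\[
\int\frac{|\rho_\varphi(M)K_{it_\varphi}(2\pi My)|^2}{m_\varphi^2}\,d\varphi
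\ll(MNU)^\eps\,U^2M^{2\theta}\bigl(1+(My)^{-\theta_N-\eps}\bigr)^2 .
\]
The proposition follows from these two bounds by the Cauchy--Schwarz inequality.\qed

\end{document}
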